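\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\eps{\varepsilon}
\def\e{\mathrm{e}}
\def\p{\partial}
\def\dif{\mathrm{d}}
\def\div{\mathop{\rm div}\nolimits}
\def\curl{\mathop{\rm curl}\nolimits}
\def\mR{{\mathbb R}}
\def\bP{{\mathbf P}}
\def\bQ{{\mathbf Q}}
\def\bE{{\mathbf E}}
\def\EQ{{\mathbf E}^{\mathbf Q}}
\def\1{{\mathbf 1}}
\def\sL{{\mathscr L}}
\def\sM{{\mathscr M}}
\def\sG{{\mathscr G}}
\def\sF{{\mathscr F}}
\def\sS{{\mathscr S}}
\def\cE{{\mathcal E}}
\def\cU{{\mathcal U}}
\def\cY{{\mathcal Y}}
\def\<{\langle}
\def\>{\rangle}
\def\leq{\leqslant}
\def\geq{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[Radiating charges and Vlasov-Maxwell equations]
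{Propagation of chaos for radiating charges and relativistic Vlasov-Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three dimensional relativistic Vlasov-Maxwell system, and its Fokker-Planck
version, from $N$ rigid charges of radius $r$ coupled to the electromagnetic field.
Retardation, radiation and the self-force are all retained. The momenta are perturbed by
independent Brownian motions of amplitude $\sigma$, which may vanish in the limit.
If $r\to0$ and $Nr\gg\sigma^{-2}+\log N$, then the trajectories converge, and the field
converges in the energy norm, for as long as the limiting solution is regular.
Thus every radius $r=N^{-\beta}$ with $0<\beta<1$ is reached with polynomially vanishing
noise, while convergence in energy is impossible for $\beta\geq1$.
The earlier derivation, which uses no noise, requires $\beta<1/12$.

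\bigskip
\noindent\textbf{Keywords}: Propagation of chaos, Vlasov-Maxwell system, second order SDE,
Krylov's estimate, partial Girsanov transform, self-force.

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} 60H10, 35Q83, 35Q84, 82C22.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The object of this paper is the following system of $N$ second order SDEs in $\mR^3$:
\begin{align}\label{SDE}
\dif X^i_t=v(P^i_t)\dif t,\qquad
\dif P^i_t=\sL\big(\chi_r*F_t(X^i_t),P^i_t\big)\dif t+\sigma\dif W^i_t,
\end{align}
in which the electromagnetic field $F=(E,B)$ solves Maxwell's equations
\begin{align}\label{MAX}
\begin{split}
\p_tE&=\curl B-\frac1N\sum_{i=1}^Nv(P^i_t)\chi_r(\cdot-X^i_t),\qquad \p_tB=-\curl E,\\
\div E&=\frac1N\sum_{i=1}^N\chi_r(\cdot-X^i_t),\qquad \div B=0.
\end{split}
\end{align}
Here $N\geq3$, $r,\sigma\in(0,1]$, and $W^1,\dots,W^N$ are independent Brownian motions on a
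stochastic basis $(\Omega,\sF,\bP;(\sF_t)_{t\geq0})$. The energy, the velocity and the Lorentz
force are
$$
\gamma(p):=\sqrt{1+|p|^2},\qquad v(p):=p/\gamma(p),\qquad \sL(F,p):=E+v(p)\times B.
$$
The charge profile is $\chi_r(x):=r^{-3}\chi(x/r)$, where $\chi$ is a smooth radial probability
density supported in the unit ball. For $\sigma=0$ this is the Abraham model of classical
electrodynamics \cite{Sp} in the mean-field scaling. Each charge feels the whole field,
including the part it has emitted itself. A positive radius is part of the model, since a
point charge has infinite self-energy.

As $N\to\infty$, $r\to0$ and $\sigma\to\bar\sigma\in[0,1]$, one expects the empirical measure of
$Z^i:=(X^i,P^i)$ and the field to converge to a solution $(f,\bar F)$, $\bar F=(\bar E,\bar B)$, of
\begin{align}\label{VM}
\left\{
\begin{aligned}
&\p_tf+v(p)\cdot\nabla_xf+\sL(\bar F,p)\cdot\nabla_pf=\tfrac{\bar\sigma^2}2\Delta_pf,\\
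&\p_t\bar E=\curl\bar B-j,\quad \p_t\bar B=-\curl\bar E,\quad\div\bar E=\rho,\quad\div\bar B=0,
\end{aligned}
\right.
\end{align}
where $\rho:=\int f\dif p$ and $j:=\int vf\dif p$. For $\bar\sigma=0$ this is the relativistic
Vlasov-Maxwell system, the basic model of collisionless plasmas. For $\bar\sigma>0$ it is a
nonlinear kinetic Fokker-Planck equation. In both cases $f_t$ is the density of
$\bar Z^i_t=(\bar X^i_t,\bar P^i_t)$, the solution of the second order McKean-Vlasov SDE
\begin{align}\label{MV}
\dif\bar X^i_t=v(\bar P^i_t)\dif t,\quad
\dif\bar P^i_t=\sL\big(\bar F_t(\bar X^i_t),\bar P^i_t\big)\dif t+\bar\sigma\dif W^i_t,\quad
\bar Z^i_0=Z^i_0.
\end{align}

\medskip

For Lipschitz pair forces the mean-field limit is classical \cite{BH,Do,Sz}.
Zhang \cite{Zh} constructed solutions of second order McKean-Vlasov SDEs with singular
kernels by means of Krylov's estimates, and pointed to propagation of chaos for singular
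forces as the intended application \cite[Remark 1.4]{Zh}.
For instantaneous pair forces much is now known. Hauray and Jabin \cite{HJ} treated
singularities $|x|^{-\alpha}$ with $\alpha<1$, and Lazarovici and Pickl \cite{LP} treated the
Coulomb force cut off at $N^{-\beta}$, $\beta<1/3$. Bresch, Duerinckx and Jabin \cite{BDJ}
covered locally square integrable forces. Duerinckx and Jabin \cite{DJ} reached the planar
Coulomb force, and Nam and Nguyen \cite{NN} the sub-Coulomb forces in dimension three with
microscopic noise. With fixed noise, the repulsive Vlasov-Poisson-Fokker-Planck equation was
derived by Bresch, Jabin and Soler \cite{BJS} in the plane and by Feng and Wang \cite{FW} in
space; see also Jiang and Wu \cite{JW}.

Much less is known when the interaction is carried by a field. The force is then retarded and
depends on the accelerations, and the law of the particles alone solves no closed Liouville
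equation. For a \emph{fixed} radius, Elskens, Kiessling and Ricci \cite{EKR} treated a scalar wave
field, and Golse \cite{Go} derived a regularized Vlasov-Maxwell system. Lazarovici \cite{La}
derived \eqref{VM} itself, with $\sigma=\bar\sigma=0$, for $r\geq N^{-\beta}$ and $\beta<1/12$.
To our knowledge this is the smallest radius treated so far. Such charges are far larger than
the interparticle distance $N^{-1/3}$. The natural limit of the model is the classical
electron radius $r\asymp N^{-1}$, where the self-energy of a charge becomes comparable to its
rest energy. We show that, with a vanishing noise, one can go down to this scale up to a logarithm.

\subsection{Main results}
Fix $T>0$ and $\bar\sigma\in[0,1]$. We assume that the limit is regular in the following sense.
\begin{itemize}
\item[{\bf (H)}] $(f,\bar F)$ solves \eqref{VM} on $[0,T]$, and $f_0$ is a probability density
supported in $\{|x|,|p|\leq R_0\}$. The function $f\geq0$ is $C^1$ in $(t,x,p)$ and $C^2$ in $p$,
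and for some $C,c>0$,
$$
f+|\nabla_{x,p}f|+|\nabla^2_pf|\leq C\e^{-c|p|^2}\1_{\{|x|\leq C\}}.
$$
Moreover, $\bar F\in C([0,T];L^2)\cap L^\infty([0,T];W^{1,\infty})$.
\end{itemize}
No smallness of $T$ or of the data is required. For $\bar\sigma=0$, {\bf (H)} is satisfied by
smooth finite energy solutions with compactly supported $f$. These persist as long as the
momentum support stays bounded \cite{GS}.

The initial field has to satisfy Gauss's law, so it must depend on the particles.
A point charge with constant velocity $w$, $|w|<1$, carries the boosted Coulomb field
$$
S_w:=\big(-\nabla\phi_w+w(w\cdot\nabla\phi_w),\ -w\times\nabla\phi_w\big),\quad
\phi_w(x):=\frac1{4\pi\sqrt{(1-|w|^2)|x|^2+(w\cdot x)^2}}.
$$
Let $Z^1_0,\dots,Z^N_0$ be $\sF_0$-measurable and independent with density $f_0$, and put
\begin{align}\label{INI}
F_0:=\bar F_0-\bar S+\frac1N\sum_{i=1}^N\chi_r*S_{v(P^i_0)}(\cdot-X^i_0),\quad
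\bar S:=\int S_{v(p)}(\cdot-x)f_0(x,p)\dif x\dif p.
\end{align}
Thus every charge starts with its own Coulomb field, on top of the deterministic
divergence-free field $\bar F_0-\bar S$. The error and the small parameter are
\begin{align*}
\mathcal D_N&:=\sup_{t\leq T}\bE\|F_t-\bar F_t\|^2_{L^2}
+\max_{i\leq N}\bE\Big(1\wedge\sup_{t\leq T}|Z^i_t-\bar Z^i_t|^2\Big),\\
\eps&:=\frac{\sigma^{-2}+\log N}{Nr}.
\end{align*}
The processes $\bar Z^i$ are independent and identically distributed. Hence $\mathcal D_N\to0$
implies propagation of chaos on path space.

Our first result is the derivation of the Vlasov-Maxwell system.

\begin{theorem}\label{T1}
Assume {\bf (H)} with $\bar\sigma=0$. There are $\eps_0,C>0$, depending only on $T,\chi$ and
$(f,\bar F)$, such that whenever $\eps\leq\eps_0$,
$$
\mathcal D_N\leq C\left(\frac{\sigma^{-2}+\log N}{Nr}+\sigma^2+r^2\right).
$$
\end{theorem}

The second result concerns noise that survives in the limit.

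\begin{theorem}\label{T2}
Assume {\bf (H)} with $\bar\sigma>0$. If $\sigma_N\to\bar\sigma$, $r_N\to0$ and
$Nr_N/\log N\to\infty$, then $\mathcal D_N\to0$.
\end{theorem}

\begin{remark}
(i) With $\sigma^2=(Nr)^{-1/2}$, Theorem \ref{T1} gives $\mathcal D_N\to0$ for every sequence
of radii such that $\log N/N\ll r\ll1$. For $r=N^{-\beta}$, $0<\beta<1$, the rate is
$N^{-\min\{2\beta,(1-\beta)/2\}}$.

(ii) This range is optimal up to the logarithm. Take any initial field satisfying Gauss's law.
Projecting onto gradients and using independence, we find
$$
\bE\|E_0-\bar E_0\|_{L^2}^2
\geq\frac1N\Big(\|\chi_r\|^2_{\dot H^{-1}}-\|\chi_r*\rho_0\|^2_{\dot H^{-1}}\Big)
\geq\frac c{Nr}-\frac CN.
$$
So $\mathcal D_N\to0$ forces $Nr\to\infty$.

(iii) The proof needs $\sigma^2\gg(Nr)^{-1}$ and says nothing about $\sigma=0$.
In particular, Theorem \ref{T1} does not contain the result of \cite{La}, and the noiseless
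problem at these radii is left open.
\end{remark}

As in \cite{Zh}, the proof rests on a Krylov estimate. Here the only a priori information on the
field is its $L^2$-norm, which is far too weak for perturbative kinetic regularity theory.
We use Liouville's theorem instead: a test particle in an \emph{arbitrary} field that is
independent of its initial state has a bounded phase space density. Three steps reduce the
problem to this fact.

First, a change of measure removes the action of one tagged charge on the other charges.
Partial Girsanov transforms were introduced for mean-field limits by Jabir, Talay and
Toma\v sevi\'c \cite{JTT}, see also \cite{To}. There the drift of the tagged particle is removed
as well, whereas we must keep it.

Second, the self-force has memory and destroys the Liouville property. Its part driven by the
noise has size $\sigma N^{-1}r^{-3/2}$, so removing it directly by Girsanov's theorem would
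require $r\gg N^{-2/3}$. We prove a version of the classical mass renormalization
(cf.\ \cite{Sp}) for velocities that are merely continuous. A feedback control, in the spirit
of asymptotic couplings \cite{HMS}, then produces a test particle that stays within distance
$r$ of the true charge.

Third, we close the estimate with a modulated field energy (cf.\ \cite{BMP} for modulated
energies for the Vlasov-Maxwell system). A charge over which we lose control can return to the
field at most the kinetic energy it has at that moment, plus what it later receives from the
noise. This avoids any pointwise bound on the microscopic field.

\subsection{Plan of the paper}
Section 2 contains the energy estimate and the form of Liouville's theorem that we need.
Section 3 is deterministic and concerns the field and the self-force of one charge.
In Section 4 we construct the change of measure and prove Krylov's estimate.
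The two theorems are proved in Section 5.

We write $\|\cdot\|$ and $\<\cdot,\cdot\>$ for the norm and inner product of $L^2(\mR^3)$, and
$G^{\rm e}$ for the electric part of a field $G$. Unless stated otherwise, $C$ and $c$ are
positive constants depending only on $T,\chi,\bar\sigma$ and $(f,\bar F)$. We also set
\begin{align}\label{PAR}
\mu:=\frac1{Nr},\quad \ell:=1+\sigma^2\log N,\quad \nu:=\mu\ell=\sigma^2\eps,\quad
\delta:=\eps+r^2+|\sigma^2-\bar\sigma^2|.
\end{align}
Note that $N^{-1}\leq\mu\leq\nu\leq\eps\leq\delta$ and $|\sL(F,p)|\leq\sqrt2|F|$.

\section{Preliminary}

\subsection{The particle system and its energy}
The operator $\mathcal A(E,B):=(\curl B,-\curl E)$ generates a unitary group on $L^2$.
Hence, if $F,J\in C([0,T];L^2)$ and $\p_tF=\mathcal AF-(J,0)$, then
\begin{align}\label{POY}
\tfrac12\|F_t\|^2=\tfrac12\|F_0\|^2-\int_0^t\<F^{\rm e}_s,J_s\>\dif s.
\end{align}
In mild form, \eqref{SDE}-\eqref{MAX} is an integral equation in $\mR^{6N}\times L^2$ with locally
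Lipschitz nonlinearity, and $\|F_t\|\leq\|F_0\|+t\|\chi_r\|$. So it has a unique global solution
for \emph{arbitrary} continuous driving paths, and the solution is a continuous non-anticipating
function of the data. The same is true if one charge is deleted.
The constraints in \eqref{MAX} hold at time zero by \eqref{INI} and are propagated.
By uniqueness, the joint law of the particles and the field is invariant under permutations of
the particles.

Since $v\cdot\sL(F,p)=v\cdot E$, It\^o's formula gives
\begin{align}\label{KIN}
\dif\gamma(P^i_t)=v(P^i_t)\cdot\chi_r*E_t(X^i_t)\dif t+\sigma v(P^i_t)\cdot\dif W^i_t
+\tfrac{\sigma^2}2\Delta\gamma(P^i_t)\dif t,
\end{align}
and $0\leq\Delta\gamma\leq3$. Put $\cE(t):=\bE\|F_t-\bar F_t\|^2$.

\begin{lemma}\label{L21}
We have $\cE(0)\leq C(\mu+r^2)$ and $\sup_{t\leq T}\cE(t)\leq C(1+\mu)$. Moreover, there is a
constant $K\geq2$, independent of $N,r,\sigma$, such that
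$$
\bP\Big(\sup_{t\leq T}\|F_t-\bar F_t\|\geq K-1\Big)\leq C(\mu+r^2).
$$
\end{lemma}

\begin{proof}
For $|p|\leq R_0$ we have $|S_{v(p)}(x)|\leq C|x|^{-2}$. Hence $\|\chi_r*S_{v(p)}\|^2\leq C/r$,
and $\bar S\in H^1$ because $f_0\in C^1_c$. By independence,
$$
\cE(0)\leq\|\chi_r*\bar S-\bar S\|^2+C/(Nr)\leq C(r^2+\mu).
$$
By \eqref{POY} and \eqref{KIN}, the work terms cancel in the total energy
$\frac12\|F_t\|^2+\frac1N\sum_i\gamma(P^i_t)$. Therefore
$$
\tfrac12\|F_t\|^2\leq\tfrac12\|F_0\|^2+1+R_0+\tfrac32T+M_t,\qquad
M_t:=\frac\sigma N\sum_i\int_0^tv(P^i_s)\cdot\dif W^i_s.
$$
Taking expectations gives the second bound. By Doob's inequality,
$\bE\sup_{t\leq T}M_t^2\leq4T/N$. On the event $\{\|F_0-\bar F_0\|\leq1,\ \sup_t|M_t|\leq1\}$ the
norm $\|F_t\|$ is bounded by a constant. Chebyshev's inequality now gives the last bound.
\end{proof}

\subsection{Test particles}
Let $\hat v:\mR^3\to\mR^3$ be bounded and Lipschitz. Let $H_t(x)$ be a deterministic bounded
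measurable field, Lipschitz in $x$ uniformly in $t$. Consider
\begin{align}\label{TEST}
\dif x_t=\hat v(p_t)\dif t,\qquad \dif p_t=\sL(H_t(x_t),p_t)\dif t+\sigma\dif W_t.
\end{align}

\begin{lemma}\label{L22}
Suppose that $(x_0,p_0)$ is independent of $W$ and has a bounded density $g_0$. Then $(x_t,p_t)$
has a density $g_t$ with $\|g_t\|_\infty\leq\|g_0\|_\infty$, and
$$
\|g_t-f_t\|_{L^2(\mR^6)}\leq\|g_0-f_0\|_{L^2(\mR^6)}+\int_0^t\|\sS_s\|_{L^2(\mR^6)}\dif s,
$$
where
$$
\sS:=(\hat v-v)\cdot\nabla_xf+\sL(H-\bar F,p)\cdot\nabla_pf+\tfrac12(\bar\sigma^2-\sigma^2)\Delta_pf.
$$
\end{lemma}

\begin{proof}
Since $v=\nabla\gamma$, we have $\div_p\sL(H,p)=0$. For a fixed path $W$, the pair
$(x_t,p_t-\sigma W_t)$ therefore solves an ODE with a divergence-free Lipschitz vector field.
So the flow $\Psi_{s,t}$ of \eqref{TEST} preserves Lebesgue measure. The operators
$\mathcal T_{s,t}g:=\bE(g\circ\Psi_{s,t}^{-1})$ are thus contractions on $L^2$ and $L^\infty$, and
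$g_t=\mathcal T_{0,t}g_0$. By \eqref{VM},
$$
\p_tf+\hat v\cdot\nabla_xf+\sL(H,p)\cdot\nabla_pf-\tfrac{\sigma^2}2\Delta_pf=\sS.
$$
The process $a\mapsto\Psi^{-1}_{t-a,t}(z)$ solves the SDE with the opposite drift, driven by the
Brownian motion $W_{t-a}-W_t$. It\^o's formula for $f_{t-a}(\Psi^{-1}_{t-a,t}(z))$ gives
$f_t=\mathcal T_{0,t}f_0+\int_0^t\mathcal T_{s,t}\sS_s\dif s$, and the estimate follows.
\end{proof}

The choice $(\hat v,H,\sigma)=(v,\bar F,\bar\sigma)$ confirms that $\bar Z^i_t$ has density $f_t$.

\section{Field and self-force of one charge}

Fix $c_0\in(0,1)$ and let $L:=2/(1-c_0)$. In this section constants depend only on $c_0,T,\chi$.
Let $X$ be a $C^1$ path on $(-\infty,T']$, $0\leq T'\leq T$, whose velocity $w:=\dot X$ is constant
on $(-\infty,0]$ and satisfies $|w|\leq c_0$. Its roughness at the scale of the radius is
$$
\omega_t:=\sup\{|w_s-w_{s'}|:\ s,s'\leq t,\ |s-s'|\leq Lr\}\leq2.
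$$
Let $G$ be the field of a unit charge moving along $X$:
\begin{align}\label{GG}
\p_tG=\mathcal AG-\big(w_t\chi_r(\cdot-X_t),0\big),\qquad G_0=\chi_r*S_{w_0}(\cdot-X_0).
\end{align}

We recall its representation by retarded potentials (see \cite[Chapter 2]{Sp}).
For $\zeta=\chi$ or $\zeta=\chi*\chi$, put $\zeta_r:=r^{-3}\zeta(\cdot/r)$ and
$$
D_r(a,x):=\frac a{4\pi}\int_{\mathbb S^2}\zeta_r(x-a\theta)\dif\theta=r^{-2}D_1(a/r,x/r),\qquad a\geq0.
$$
This function is smooth and vanishes at $a=0$. The set of $\theta$ with $|x-a\theta|\leq2$ has
measure at most $C(1+a)^{-2}$. Hence, for $k=0,1,2$,
\begin{align}\label{DD}
|\nabla^k_{a,x}D_r(a,x)|\leq\frac C{r^{1+k}(r+a)}\1_{\{||x|-a|\leq2r\}}.
\end{align}
By Kirchhoff's formula, the potentials
$$
(\varphi,A)(t,y):=\int_{-\infty}^tD_r(t-s,y-X_s)\,(1,w_s)\dif s
$$
solve the wave equations with sources $(1,w_t)\zeta_r(y-X_t)$. These sources satisfy the
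continuity equation, so $\p_t\varphi+\div A=0$, and
\begin{align}\label{REP}
(-\nabla\varphi-\p_tA,\curl A)(t,y)=\int_0^\infty\mathcal K_r(a,y-X_{t-a},w_{t-a})\dif a
\end{align}
solves Maxwell's equations. Here
$$
\mathcal K_r(a,x,w):=\big(-\nabla_xD_r-w\p_aD_r,\ \nabla_xD_r\times w\big)(a,x).
$$
For a uniform motion, $\varphi(t,y)=\zeta_r*\phi_w(y-X_t)$ and the field is $\zeta_r*S_w(y-X_t)$.
By uniqueness, \eqref{REP} equals $G_t(y)$ if $\zeta=\chi$, and $\chi_r*G_t(y)$ if $\zeta=\chi*\chi$.

\subsection{Pointwise bound on the field}

\begin{lemma}\label{L31}
For $t\in[0,T']$, $y\in\mR^3$ and $d:=|y-X_t|$,
$$
|G_t(y)|+|\chi_r*G_t(y)|\leq\frac C{(r+d)^2}+\frac{C\omega_t}{r(r+d)}\1_{\{d\leq C\}}.
$$
\end{lemma}

\begin{proof}
The function $a\mapsto a-|y-X_{t-a}|$ increases with slope at least $1-c_0$. It has a unique zero
$a_*\geq0$, and $d\leq2a_*$. Let $X^\flat$ be the uniform motion tangent to $X$ at time $t-a_*$,
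and let $w^\flat$ be its velocity. The corresponding zero for $X^\flat$ is again $a_*$.
Since $|y-X^\flat_t|\geq(1-c_0)a_*$, the field of $X^\flat$ satisfies
$$
|\zeta_r*S_{w^\flat}(y-X^\flat_t)|\leq C(r+d)^{-2}.
$$
By \eqref{DD}, for both paths the integrand in \eqref{REP} vanishes unless $|a-a_*|\leq Lr$.
For such $a\geq0$,
$$
|w_{t-a}-w^\flat|\leq\omega_t,\qquad |X_{t-a}-X^\flat_{t-a}|\leq Lr\omega_t,\qquad r+d\leq C(r+a).
$$
By \eqref{DD} again, the two fields differ by at most
$$
2Lr\cdot C\Big(\frac{\omega_t}{r^2(r+d)}+\frac{Lr\omega_t}{r^3(r+d)}\Big)\leq\frac{C\omega_t}{r(r+d)}.
$$
If $d>2(T+L)$, then only negative times contribute, and the two fields coincide.
\end{proof}

\subsection{Mass renormalization for rough velocities}
Write $\chi_r*G_t(X_t)=(E^\circ_t,B^\circ_t)$. The self-force is
$\Lambda_t:=E^\circ_t+w_t\times B^\circ_t$.

\begin{lemma}\label{L32}
There is a smooth map $\Pi:\mR^3\to\mR^3$, depending only on $\chi$ and $c_0$, such that for
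$t\in[0,T']$,
$$
\Lambda_t=-\frac1r\dot\Theta_t+\frac1{r^2}b_t,\qquad \Theta_t=\Pi(w_t)+\xi_t,\qquad
|\xi_t|\leq C\omega_t,\quad|b_t|\leq C\omega_t^2.
$$
Here $\Theta$ is $C^1$, $b$ is continuous, and $\Theta_t,b_t$ depend only on the path up to time $t$.
In particular $\xi_0=0$.
\end{lemma}

\begin{proof}
Replacing $X_t$ by $r^{-1}X_{rt}$, we may assume $r=1$; the argument does not use the length of
the time interval. Let $D=D_1$ with $\zeta=\chi*\chi$. For $0<a\leq L$ put
$m=m(t,a):=a^{-1}\int_{t-a}^tw_s\dif s$, so that $X_t-X_{t-a}=am$.
For a fixed vector $w$ we have $w\times\curl A=\nabla(w\cdot A)-(w\cdot\nabla)A$. Hence
\begin{align}\label{SF}
\Lambda_t=-\frac{\dif}{\dif t}A(t,X_t)+\int_0^L(w_t\cdot w_{t-a}-1)\nabla_xD(a,am)\dif a.
\end{align}
The values $a>L$ do not contribute, by \eqref{DD}. Define
$$
h(a,w):=(|w|^2-1)\nabla_xD(a,aw),\qquad k(a,w):=\nabla_xD(a,aw)\otimes w.
$$
The potential $\int_0^\infty D(a,x+aw)\dif a=\zeta*\phi_w(x)$ is even in $x$. Its gradient at
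$x=0$ vanishes, so
\begin{align}\label{ZERO}
\int_0^Lh(a,w)\dif a=0,\qquad|w|\leq c_0.
\end{align}
Expanding $w_t\cdot w_{t-a}$ around $m$, we see that the integrand in \eqref{SF} equals
\begin{align}\label{EXP}
h(a,m)+k(a,m)(w_t+w_{t-a}-2m)+O(\omega_t^2).
\end{align}
Here and below the errors are uniform in $a\in(0,L]$. Put
$$
\alpha_1:=\int_{t-a}^t\Big(1-\frac{t-s}a\Big)h(a,w_s)\dif s,\qquad
\alpha_2:=\int_{t-a}^t\Big(1-2\frac{t-s}a\Big)w_s\dif s.
$$
In Taylor's formula for $h(a,w_s)$ around $m$, the linear term has zero average over $[t-a,t]$. So
$$
h(a,m)=\frac1a\int_{t-a}^th(a,w_s)\dif s+O(\omega_t^2)=h(a,w_t)-\p_t\alpha_1+O(\omega_t^2).
$$
Next, $\p_t\alpha_2=w_t+w_{t-a}-2m$. The weight in $\alpha_2$ has mean zero, so
$|\alpha_2|\leq a\omega_t$, while $|\p_tm|\leq\omega_t/a$. Therefore
$$
k(a,m)(w_t+w_{t-a}-2m)=\p_t\big(k(a,m)\alpha_2\big)+O(\omega_t^2).
$$
Insert the last two identities into \eqref{EXP} and use \eqref{ZERO}. We obtain
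$\Lambda_t=-\dot\Theta_t+O(\omega_t^2)$, with
$$
\Theta_t:=\int_0^L\Big(D(a,am)w_{t-a}+\alpha_1-k(a,m)\alpha_2\Big)\dif a.
$$
Finally, $\Theta_t=\Pi(w_t)+O(\omega_t)$, where
$\Pi(w):=\int_0^L\big(D(a,aw)w+\frac a2h(a,w)\big)\dif a$.
\end{proof}

\section{Krylov's estimate for a tagged charge}

In this section and the next, $R\geq1$ is a parameter, and
$$
\bar R:=\big(R_0+\sqrt2T\|\bar F\|_\infty+\sqrt{2T}+3\big)R,\qquad c_0:=\bar R/\sqrt{1+\bar R^2}.
$$
The constants $C,c$ do not depend on $R$, while $C_R$ may. We always assume $\eps\leq\eps_R$, with
$\eps_R\in(0,1)$ small enough. In particular $r\geq1/N$. The letter $\eta$ denotes any
quantity of the form
$$
\eta=C_R\delta+C\bar\sigma^2\e^{-cR^2}.
$$
This form is preserved under multiplication by a fixed power of $R$. For Theorem \ref{T1} only
$R=1$ is needed.

We tag the first charge, and write $Z=(X,P):=Z^1$ and $W:=W^1$. Extend $X$ to negative times by
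uniform motion, let $G$ be its field \eqref{GG}, and put
$$
F':=F-G/N.
$$
Then $F'$ solves Maxwell's equations with the current of the charges $2,\dots,N$, and $F'_0$ is a
function of $Z^2_0,\dots,Z^N_0$.

\subsection{Localization}
All infima below are over $t\in[0,T]$, with $\inf\emptyset=\infty$, and ``up to $\tau$'' means on
$[0,\tau\wedge T]$. Define
\begin{align*}
\tau_1&:=\inf\Big\{t:\int_0^t|\chi_r*(F'_s-\bar F_s)(X_s)|^2\dif s\geq R^2\Big\},\\
\tau_2&:=\inf\Big\{t:\sigma|W_t|\geq R\ \text{ or }
\sup_{s,s'\leq t,\,|s-s'|\leq r}|W_s-W_{s'}|\geq10\sqrt{r\log N}\Big\},\\
\tau_3&:=\inf\{t:\|F'_t-\bar F_t\|\geq K\},\qquad\tau^\circ:=\tau_1\wedge\tau_2\wedge\tau_3.
\end{align*}

\begin{lemma}\label{L41}
Up to $\tau^\circ$ we have
$$
|P_t|\leq\bar R-1,\qquad\omega_t\leq C_R\sqrt{r\ell},\qquad\|G_t\|^2\leq C_R\frac\ell r,\qquad
\Big|\frac1N\int_0^t\Lambda_s\dif s\Big|\leq C_R\nu.
$$
\end{lemma}

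\begin{proof}
Let $\tau_0:=\inf\{t:|P_t|\geq\bar R\}$. Up to $\tau_0\wedge\tau^\circ$, Section 3 applies with
$w=v(P)$. By Lemma \ref{L32},
\begin{align}\label{REN}
\dif(P_t+\mu\Theta_t)=\Big[\sL\big(\chi_r*F'_t(X_t),P_t\big)+\frac\mu rb_t\Big]\dif t+\sigma\dif W_t.
\end{align}
Integrate over a subinterval of $[0,t]$ of length at most $Lr$. By the Cauchy-Schwarz inequality
and the definitions of $\tau_1,\tau_2$, the Lorentz force and the noise contribute at most
$C_R\sqrt{r\ell}$. The terms with $\Theta$ and $b$ contribute at most $C_R\mu\omega_t$, because
$\omega_t\leq2$. Since $v$ is $1$-Lipschitz,
$$
\omega_t\leq C_R\sqrt{r\ell}+C_R\mu\omega_t.
$$
For small $\eps_R$ this is the second estimate. The third follows from Lemma \ref{L31}, and the
fourth from $|\Theta|\leq C_R$ and $|b|\leq C_Rr\ell$. Consequently
$$
|P_t|\leq R_0+\sqrt2T\|\bar F\|_\infty+\sqrt{2T}R+R+C_R\nu\leq\bar R-1.
$$
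So $\tau_0$ is not reached up to $\tau^\circ$.
\end{proof}

\subsection{A test particle shadowing the charge}
For a field $U$, define the local average
$$
\sM U(x):=\Big(r^{-3}\int_{|y-x|\leq2r}|U(y)|^2\dif y\Big)^{1/2}.
$$
By Fubini's theorem and the Cauchy-Schwarz inequality, for $|x'-x|\leq r$,
\begin{align}\label{MM}
\|\sM U\|\leq C\|U\|,\qquad|\chi_r*U(x')|+r|\nabla\chi_r*U(x')|\leq C\sM U(x).
\end{align}
Put $\Phi(p):=p+\mu\Pi(v(p))$. For small $\eps_R$ this is a diffeomorphism of $\mR^3$. With the
renormalized velocity $\hat v:=v\circ\Phi^{-1}$, we have
\begin{align}\label{PHI}
\|\Phi-{\rm id}\|_{W^{1,\infty}}+\|\hat v-v\|_{W^{1,\infty}}\leq C_R\mu.
\end{align}

\begin{lemma}\label{L42}
There are continuous adapted processes $\hat Z=(\hat X,\hat P)$ and $u^1$, defined up to
$\tau^\circ$, such that $\hat Z_0=(X_0,\Phi(P_0))$ and
\begin{align}
&\dif\hat X_t=\hat v(\hat P_t)\dif t,\quad
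\dif\hat P_t=\sL\big(\chi_r*F'_t(\hat X_t),\hat P_t\big)\dif t+\sigma(\dif W_t+u^1_t\dif t),\label{HAT}\\
&r^{-1}|\hat X_t-X_t|+|\hat P_t-P_t|\leq C_R\nu\leq\tfrac12,\label{CLO}\\
&\sigma|u^1_t|\leq C_R\nu\big(1+\sM(F'_t-\bar F_t)(\hat X_t)\big).\label{U1}
\end{align}
\end{lemma}

\begin{proof}
Let $\lambda:=r^{-1/2}$, $\kappa_0:=\frac12(1+\bar R^2)^{-3/2}$ and $\kappa:=3+8/\kappa_0$.
Solve the random Lipschitz ODE
$$
\dot x=\hat v(P+\mu\Theta+y)-v(P),\qquad\dot y=-\kappa\lambda(y+\lambda x),\qquad x_0=y_0=0,
$$
and put $\hat X:=X+x$ and $\hat P:=P+\mu\Theta+y$. By \eqref{REN}, equation \eqref{HAT} holds with
\begin{align}\label{U2}
\sigma u^1:=\sL\big(\chi_r*F'(X),P\big)-\sL\big(\chi_r*F'(\hat X),\hat P\big)+\frac\mu rb+\dot y.
\end{align}
We have $\hat P=\Phi(P)+\mu\xi+y$ and $v(P)=\hat v(\Phi(P))$. Thus $\dot x=\Sigma(y+\mu\xi)$, where
$\Sigma$ is the average of $\nabla\hat v$ over the segment from $\Phi(P)$ to $\hat P$.
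As long as $|y|\leq\frac12$, this segment lies in $\{|p|\leq\bar R\}$. The symmetric matrix
$\nabla v$ has eigenvalues $\gamma^{-1}$ and $\gamma^{-3}$. So \eqref{PHI} gives $|\Sigma|\leq2$ and
$z\cdot\Sigma z\geq\kappa_0|z|^2$ for all $z\in\mR^3$.

Put $z_1:=\lambda x$ and $z_2:=y+\lambda x$. By Young's inequality and $|\xi|^2\leq C_Rr\ell$,
\begin{align*}
\frac1{2\lambda}\frac{\dif}{\dif t}\big(|z_1|^2+|z_2|^2\big)
&=-\kappa|z_2|^2+(z_1+z_2)\cdot\Sigma(z_2-z_1+\mu\xi)\\
&\leq-\kappa_0|z_1|^2-(\kappa-2)|z_2|^2+4|z_1||z_2|+2\mu|\xi|(|z_1|+|z_2|)\\
&\leq-\frac{\kappa_0}4\big(|z_1|^2+|z_2|^2\big)+C_R\mu^2r\ell.
\end{align*}
Hence $|z_1|+|z_2|\leq C_R\nu\sqrt r$. In particular $|y|$ never reaches $\frac12$, and
$$
r^{-1}|x|+|y|+|\dot y|\leq C_R\nu.
$$
This proves \eqref{CLO}. Estimate \eqref{U1} follows from \eqref{U2}, \eqref{MM} and \eqref{CLO},
since $\mu|b|/r\leq C_R\nu$ and $\sM\bar F\leq C$.
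\end{proof}

\subsection{Partial Girsanov transform}
Up to $\tau^\circ$, define
$$
u^i_t:=\frac1{N\sigma}\sL\big(\chi_r*G_t(X^i_t),P^i_t\big),\qquad i=2,\dots,N.
$$
Set $u:=(u^1,\dots,u^N)$, and $u:=0$ after $\tau^\circ$. Let
$$
\Gamma_t:=\exp\Big\{-\sum_{i=1}^N\int_0^tu^i_s\cdot\dif W^i_s-\frac12\int_0^t|u_s|^2\dif s\Big\},
$$
and
$$
\tau_4:=\inf\{t:|\Gamma_t-1|\geq\tfrac12\},\qquad\tau:=\tau^\circ\wedge\tau_4,\qquad
\bQ:=\Gamma_{\tau\wedge T}\bP.
$$
The stopped process $\Gamma_{\cdot\wedge\tau}$ is a bounded martingale. So $\bQ$ is a probability
measure, $\bQ=\bP$ on $\sF_0$, and
\begin{align}\label{EQV}
\tfrac12\bP\leq\bQ\leq\tfrac32\bP.
\end{align}
By Girsanov's theorem, under $\bQ$ the processes
$\widetilde W^i_t:=W^i_t+\int_0^{t\wedge\tau}u^i_s\dif s$ are independent Brownian motions on
$[0,T]$, independent of $\sF_0$.

Let $\sG$ be the $\sigma$-field generated by $(Z^i_0,\widetilde W^i)_{i\geq2}$.
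Solve \eqref{SDE}-\eqref{MAX} on $[0,T]$ with the first charge deleted, with initial data
$((Z^i_0)_{i\geq2},F'_0)$ and driving paths $(\widetilde W^i)_{i\geq2}$. Denote the solution by
$((\widetilde Z^i)_{i\geq2},\widetilde F)$. It is $\sG$-measurable. By the choice of $u^i$ and
pathwise uniqueness,
$$
\widetilde Z^i=Z^i\quad(i\geq2),\qquad\widetilde F=F'\qquad\text{up to }\tau.
$$
Define the $\sG$-measurable field
$$
U_t:=(\widetilde F_t-\bar F_t)\1_{\{\sup_{s\leq t}\|\widetilde F_s-\bar F_s\|<K\}}.
$$
Then
\begin{align}\label{UU}
\|U_t\|\leq K,\qquad U_t=F'_t-\bar F_t\ \text{ on }\{t<\tau\}.
\end{align}
Finally, put
$$
\cU(t):=\EQ\|U_t\|^2,\qquad q(t):=\bP(\tau\leq t).
$$

\begin{lemma}[Krylov's estimate]\label{L43}
For $t\in[0,T]$, the measure $\bQ(\hat Z_t\in\cdot\,,\,t<\tau\,|\,\sG)$ has a density $g_t$. It
is bounded by $2\|f_0\|_\infty$ and supported in $\{|p|\leq\bar R\}$. In particular, for every
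$\sG\otimes\mathscr B(\mR^3)$-measurable $\psi\geq0$,
\begin{align}\label{KRY}
\EQ\big(\psi(\hat X_t)\1_{\{t<\tau\}}\big)\leq CR^3\,\EQ\|\psi\|_{L^1(\mR^3)}.
\end{align}
Moreover,
\begin{align}\label{DEN}
\EQ\|g_t-f_t\|^2_{L^2(\mR^6)}\leq\eta+Cq(t)+C\int_0^t\cU(s)\dif s.
\end{align}
\end{lemma}

\begin{proof}
Let $Y$ solve \eqref{TEST} on $[0,T]$ with $H=\chi_r*(\bar F+U)$, driving path $\widetilde W^1$ and
$Y_0=(X_0,\Phi(P_0))$. By \eqref{HAT}, \eqref{UU} and pathwise uniqueness, $Y=\hat Z$ up to $\tau$.
Under $\bQ$, the objects $Y_0$, $\widetilde W^1$ and $\sG$ are independent. So Lemma \ref{L22}
applies conditionally on $\sG$.

Let $\tilde g_t$ be the conditional density of $Y_t$. By \eqref{PHI} and $f_0\in C^1_c$,
$$
\|\tilde g_0\|_\infty\leq2\|f_0\|_\infty,\qquad\|\tilde g_0-f_0\|_{L^2(\mR^6)}\leq C_R\mu.
$$
We also have $\|\chi_r*\bar F-\bar F\|_\infty\leq Cr$. Thus Lemma \ref{L22} and {\bf (H)} give
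$\|\tilde g_t\|_\infty\leq2\|f_0\|_\infty$ and
$$
\|\tilde g_t-f_t\|_{L^2(\mR^6)}\leq C_R\mu+Cr+C|\sigma^2-\bar\sigma^2|+C\int_0^t\|U_s\|\dif s.
$$
The measure in the statement is dominated by the conditional law of $Y_t$. So $g_t$ exists,
$0\leq g_t\leq\tilde g_t$, and
$$
\|\tilde g_t-g_t\|^2_{L^2(\mR^6)}\leq2\|f_0\|_\infty\int(\tilde g_t-g_t)
=2\|f_0\|_\infty\,\bQ(\tau\leq t\,|\,\sG).
$$
Together with \eqref{EQV}, the last two estimates yield \eqref{DEN}. The support property follows
from Lemma \ref{L41} and \eqref{CLO}. Integrating the bound on $g_t$ in $p$ gives \eqref{KRY}.
\end{proof}

By \eqref{MM}, \eqref{CLO}, \eqref{EQV} and \eqref{KRY}, we have in particular
\begin{align}\label{KR2}
\bE\Big[\big(|\chi_r*U_t(X_t)|^2+|\sM U_t(\hat X_t)|^2\big)\1_{\{t<\tau\}}\Big]\leq CR^3\cU(t).
\end{align}
We can now show that the change of measure is close to the identity.

\begin{lemma}\label{L44}
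For $t\in[0,T]$,
\begin{align}
\bE|\Gamma_{\tau\wedge T}-1|^2&\leq C_R\eps,\label{GAM}\\
q(t)&\leq\eta+CR\int_0^t\cU(s)\dif s,\label{QQ}\\
\cU(t)&\leq\eta+C\cE(t)+Cq(t).\label{UE}
\end{align}
\end{lemma}

\begin{proof}
({\sc Step 1}) By Lemmas \ref{L31} and \ref{L41} and by \eqref{CLO}, on $\{t<\tau\}$ we have for
$i\geq2$,
$$
|u^i_t|^2\leq\frac{C_R}{N^2\sigma^2}\psi(\hat X_t-\widetilde X^i_t),\qquad
\psi(x):=\frac1{(r+|x|)^4}+\frac{\ell\,\1_{\{|x|\leq C_R\}}}{r(r+|x|)^2}.
$$
Here $\|\psi\|_{L^1}\leq C_R\ell/r$, and the position $\widetilde X^i_t$ is $\sG$-measurable.
We apply \eqref{KRY} to these terms. For $u^1$ we use \eqref{U1}, \eqref{UU} and \eqref{KR2}.
This gives
$$
\bE\big(|u_t|^2\1_{\{t<\tau\}}\big)\leq C_R\Big(\frac\ell{Nr\sigma^2}+\frac{\nu^2}{\sigma^2}\Big)\leq C_R\eps.
$$
Since $\Gamma\leq\frac32$ up to $\tau$, It\^o's isometry yields \eqref{GAM}.

({\sc Step 2}) We estimate the four ways in which $\tau$ can occur. By Chebyshev's inequality
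and \eqref{KR2},
$$
\bP(\tau=\tau_1\leq t)\leq R^{-2}\,\bE\int_0^{t\wedge\tau}|\chi_r*U_s(X_s)|^2\dif s
\leq CR\int_0^t\cU(s)\dif s.
$$
For $\tau_2$ we use $\bP(\sup_{s\leq a}|W_s|\geq x)\leq6\e^{-x^2/(6a)}$, on $[0,T]$ and on each
interval $[kr,(k+2)r]$. Since $r\geq1/N$,
$$
\bP(\tau_2\leq T)\leq6\e^{-R^2/(6\sigma^2T)}+6(1+T/r)N^{-25/12}
\leq C\sigma^2\e^{-cR^2}+C/N\leq\eta.
$$
By Lemma \ref{L41}, $\|F-F'\|^2=\|G\|^2/N^2\leq C_R\nu\leq1$ up to $\tau^\circ$. So Lemma \ref{L21}
gives $\bP(\tau=\tau_3\leq T)\leq C\delta$. Finally, $\bP(\tau=\tau_4\leq T)\leq C_R\eps$ by
\eqref{GAM}. This proves \eqref{QQ}.

({\sc Step 3}) By \eqref{UU} and the bound on $\|F-F'\|$ just used,
$$
\|U_t\|^2\leq2\|F_t-\bar F_t\|^2+C_R\nu+K^2\1_{\{\tau\leq t\}}.
$$
Now \eqref{UE} follows from \eqref{EQV}.
\end{proof}

\section{Modulated energy and proofs of the main results}

\subsection{Stability of the field and of the trajectories}
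Put $\cY(t):=\cE(t)+Rq(t)$.

\begin{proposition}\label{P51}
For $R\geq1$, $\eps\leq\eps_R$ and $t\in[0,T]$,
\begin{align}\label{KEY}
\cY(t)\leq\eta+CR^2\int_0^t\cY(s)\dif s.
\end{align}
\end{proposition}

\begin{proof}
Apply \eqref{POY} to $F-\bar F$. Since $\chi$ is even and the particles are exchangeable,
$$
\tfrac12\cE(t)=\tfrac12\cE(0)
+\bE\int_0^t\Big(\<E_s-\bar E_s,j_s\>-v(P_s)\cdot\chi_r*(E_s-\bar E_s)(X_s)\Big)\dif s.
$$
Before $\tau$ we have $F-\bar F=U+G/N$. So the time integral equals $I_1+I_2+I_3$, where
\begin{align*}
I_1&:=\int_0^{t\wedge\tau}\Big(\<U^{\rm e}_s,j_s\>-v(P_s)\cdot\chi_r*U^{\rm e}_s(X_s)\Big)\dif s,\\
I_2&:=\frac1N\int_0^{t\wedge\tau}\Big(\<G^{\rm e}_s,j_s\>-v(P_s)\cdot\chi_r*G^{\rm e}_s(X_s)\Big)\dif s,\\
I_3&:=\int_{t\wedge\tau}^t\Big(\<E_s-\bar E_s,j_s\>+v(P_s)\cdot\chi_r*\bar E_s(X_s)
-v(P_s)\cdot\chi_r*E_s(X_s)\Big)\dif s.
\end{align*}

({\sc Step 1}) By \eqref{KR2} and \eqref{EQV}, $\bE I_1^2\leq CR^3\int_0^t\cU(s)\dif s$. Hence, by
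\eqref{GAM},
$$
|\bE I_1-\EQ I_1|\leq R^3\bE|\Gamma_{\tau\wedge T}-1|^2+R^{-3}\bE I_1^2
\leq\eta+C\int_0^t\cU(s)\dif s.
$$
Next replace $(X,P)$ by $(\hat X,\hat P)$ in $I_1$. By \eqref{MM} and \eqref{CLO}, this changes the
integrand by at most $C_R\nu\,\sM U_s(\hat X_s)$. By \eqref{KR2} and $\cU\leq K^2$, it changes
$\EQ I_1$ by at most $C_R\nu$. After the replacement, the conditional $\bQ$-expectation of the
integrand given $\sG$ is
\begin{align*}
\mathcal J_s&:=\<U^{\rm e}_s,j_s\>\,\bQ(s<\tau\,|\,\sG)-\int v(p)\cdot\chi_r*U^{\rm e}_s(x)\,g_s\dif x\dif p\\
&=-\<U^{\rm e}_s,j_s\>\,\bQ(\tau\leq s\,|\,\sG)+\<U^{\rm e}_s,j_s-\chi_r*j_s\>\\
&\quad+\int v(p)\cdot\chi_r*U^{\rm e}_s(x)\,(f_s-g_s)\dif x\dif p.
\end{align*}
By {\bf (H)},
$$
\|j_s-\chi_r*j_s\|\leq Cr,\qquad\Big\|\int_{|p|>\bar R}f_s\dif p\Big\|\leq C\bar\sigma^2\e^{-cR^2}.
$$
For $\bar\sigma=0$ the last integral vanishes, since then
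$|\bar P^1_s|\leq R_0+\sqrt2T\|\bar F\|_\infty$. On $\{|p|\leq\bar R\}$ we use the Cauchy-Schwarz
inequality. Recalling $\|U_s\|\leq K$, we get
$$
|\mathcal J_s|\leq\eta+C\bQ(\tau\leq s\,|\,\sG)+Cr\|U_s\|+CR^{3/2}\|U_s\|\,\|g_s-f_s\|_{L^2(\mR^6)}.
$$
Since $R^{3/2}ab\leq R^2a^2+Rb^2$, estimate \eqref{DEN} now gives
$$
\bE I_1\leq\eta+C\int_0^t\big(R^2\cU(s)+Rq(s)\big)\dif s.
$$

({\sc Step 2}) By \eqref{POY} for $G$, the work of the self-force is a difference of field
energies. Thus, by Lemma \ref{L41},
$$
I_2=\frac1N\int_0^{t\wedge\tau}\<G^{\rm e}_s,j_s\>\dif s
+\frac{\|G_{t\wedge\tau}\|^2-\|G_0\|^2}{2N}\leq\frac{C_R\ell}{Nr}=C_R\nu.
$$

({\sc Step 3}) The first two terms of $I_3$ contribute at most
$\int_0^t\|F_s-\bar F_s\|^2\dif s+C\1_{\{\tau\leq t\}}$. For the third we use \eqref{KIN}, optional
stopping, $\gamma\geq0$ and $|P_{t\wedge\tau}|\leq\bar R$:
\begin{align*}
-\bE\int_{t\wedge\tau}^tv(P_s)\cdot\chi_r*E_s(X_s)\dif s
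&=\bE\Big[\gamma(P_{t\wedge\tau})-\gamma(P_t)+\frac{\sigma^2}2\int_{t\wedge\tau}^t\Delta\gamma(P_s)\dif s\Big]\\
&\leq CRq(t).
\end{align*}
Hence $\bE I_3\leq\int_0^t\cE(s)\dif s+CRq(t)$.

({\sc Step 4}) By the three steps and Lemma \ref{L21},
$$
\cY(t)\leq\eta+CRq(t)+C\int_0^t\big(\cY(s)+R^2\cU(s)\big)\dif s.
$$
By \eqref{QQ}, $Rq(t)\leq\eta+CR^2\int_0^t\cU(s)\dif s$. By \eqref{UE}, $\cU\leq\eta+C\cY$.
This proves \eqref{KEY}.
\end{proof}

\begin{lemma}\label{L52}
For $R\geq1$ and $\eps\leq\eps_R$, we have $\mathcal D_N\leq\eta+CR^3\sup_{t\leq T}\cY(t)$.
\end{lemma}

\begin{proof}
On $\{\tau>T\}$ the force acting on the tagged charge is
$$
\sL(\bar F_t(X_t),P_t)+\sL\big((\chi_r*\bar F_t-\bar F_t)(X_t),P_t\big)
+\sL(\chi_r*U_t(X_t),P_t)+\Lambda_t/N.
$$
The first term is Lipschitz in $Z_t$, and the second is bounded by $Cr$. The time integral of the
last term is bounded by $C_R\nu$, by Lemma \ref{L41}. Comparing with \eqref{MV} and using
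Gronwall's inequality, we obtain on this event
$$
\sup_{t\leq T}|Z_t-\bar Z^1_t|^2\leq C\int_0^T|\chi_r*U_t(X_t)|^2\dif t+Cr^2+C_R\nu^2
+C|\sigma-\bar\sigma|^2\sup_{t\leq T}|W_t|^2.
$$
Note that $|\sigma-\bar\sigma|^2\leq|\sigma^2-\bar\sigma^2|$. So by \eqref{KR2},
$$
\bE\Big(1\wedge\sup_{t\leq T}|Z_t-\bar Z^1_t|^2\Big)\leq q(T)+\eta+CR^3\int_0^T\cU(t)\dif t.
$$
The claim follows from \eqref{UE} and exchangeability.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $R=1$ and let $\eps_0$ be the corresponding $\eps_R$. Since $\bar\sigma=0$, we have
$\eta\leq C\delta=C(\eps+r^2+\sigma^2)$. The function $\cY$ is bounded by Lemma \ref{L21}. So
\eqref{KEY} and Gronwall's inequality give $\sup_{t\leq T}\cY(t)\leq C\delta$, and
Lemma \ref{L52} yields the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By assumption $\delta\to0$, so for each fixed $R$ the preceding estimates hold for large $N$.
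Let $\cE_\infty$, $q_R$ and $\cY_R$ be the pointwise upper limits of $\cE$, $q$ and $\cY$ as
$N\to\infty$. The function $\cE_\infty$ does not depend on $R$, and
$$
\cE_\infty\leq\cY_R\leq\cE_\infty+Rq_R.
$$
By Lemma \ref{L21} the functions involved are bounded uniformly in $N$. Fatou's lemma, applied to
\eqref{KEY}, \eqref{QQ} and \eqref{UE}, gives constants $C_1,c_1>0$ such that for all $R\geq1$,
\begin{align}
\cY_R(t)&\leq C_1\e^{-c_1R^2}+C_1R^2\int_0^t\cY_R(s)\dif s,\label{Y1}\\
q_R(t)&\leq C_1\e^{-c_1R^2}+C_1R\int_0^t\big(\cE_\infty(s)+q_R(s)\big)\dif s.\label{Y2}
\end{align}
Suppose that $\cE_\infty=0$ on $[0,t_0]$. This holds for $t_0=0$ by Lemma \ref{L21}. Then
\eqref{Y2} gives
\begin{align}\label{Y3}
\cY_R(t)\leq Rq_R(t)\leq C_1R\,\e^{C_1RT-c_1R^2},\qquad t\leq t_0.
\end{align}
Insert this into \eqref{Y1} and apply Gronwall's inequality on $[t_0,T]$. We get
$$
\cE_\infty(t)\leq\cY_R(t)\leq C\e^{C_1R^2(t-t_0)-c_1R^2/2},\qquad t\geq t_0.
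$$
Letting $R\to\infty$, we find that $\cE_\infty=0$ up to time $(t_0+c_1/(4C_1))\wedge T$.
After finitely many steps, $\cE_\infty=0$ on $[0,T]$, and \eqref{Y3} holds with $t_0=T$.
Finally, by Lemma \ref{L52} and \eqref{KEY},
$$
\limsup_{N\to\infty}\mathcal D_N\leq C\e^{-cR^2}+CR^5\int_0^T\cY_R(s)\dif s.
$$
By \eqref{Y3}, the right hand side tends to zero as $R\to\infty$.
\end{proof}

\end{document}
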